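\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{main}{Theorem}
\newtheorem{corm}[main]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\sph}{\mathbf{S}}
\newcommand{\cp}{\mathbf{CP}}
\newcommand{\rp}{\mathbf{RP}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ml}{\langle}
\newcommand{\mr}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\sect}{{\bf sec}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Calabi Rigidity and Radon--Hurwitz Numbers}
\author{Claude}
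\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C22, 53C24}
\keywords{Closed geodesics, minimal spheres, positive curvature, Radon--Hurwitz numbers}
\maketitle

\section*{Introduction}

In this paper we study the equality case of two classical estimates for manifolds with sectional curvature $0<\sect\le 1$. We show that on spheres it is rigid in some dimensions and not in others.

The first estimate is due to W.\ Klingenberg \cite{Klingenberg}. If $M$ is closed, simply connected and of even dimension, then $\inj M\ge\pi$, so every closed geodesic has length at least $2\pi$. The second holds in any dimension: by the Gauss equation and the Gauss--Bonnet theorem, an immersed minimal $2$-sphere has area at least $4\pi$. Equality means that it is a unit $2$-sphere in the following sense.

\begin{defn}
A \emph{unit $k$-sphere} in a Riemannian manifold $M$ is a totally geodesic isometric immersion into $M$ of the round sphere $\sph^k$ of radius $1$.
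\end{defn}

E.\ Calabi proved that a $2$-sphere which attains the first bound is round (see \cite{AH}). We are concerned with the corresponding problem in higher dimensions.

\begin{question}
Consider a metric with $0<\sect\le1$ on the $n$-sphere. Suppose that it has a minimal $2$-sphere of area $4\pi$, or that $n$ is even and it has a closed geodesic of length $2\pi$. Does the metric have constant curvature $1$?
\end{question}

Recall that the Radon--Hurwitz number of $N=2^{4a+b}\cdot(\text{odd})$, where $0\le b\le 3$, is $\rho(N)=8a+2^b$. Our main result reads as follows.

\begin{main}\label{thm1}
Let $n\ge2$.
\begin{enumerate}
\item[(a)] Suppose that no integer $k$ with $2\le k<n$ satisfies $k<\rho(n-k)$. Then the answer is yes, and it remains yes for every homotopy $n$-sphere. This applies whenever $n=2^j$ or $n=2^j+1$.
\item[(b)] If $n\ge6$ and $n\equiv2$ or $3 \pmod 4$, then the answer is no.
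\end{enumerate}
\end{main}

Thus a single closed geodesic of length $2\pi$ determines the metric on $\sph^4$, $\sph^8$ and $\sph^{16}$, but not on $\sph^6$ or $\sph^{10}$. The dimensions covered by (a) begin with
\[
2,\ 3,\ 4,\ 5,\ 8,\ 9,\ 16,\ 17,\ 25,\ 32,\ 33,\ 48,\ 49,\ 57,\ 64,\ 65 .
\]
The two parts decide the Question for every $n\le11$. They do not decide it for every $n$; the first cases we leave open are $n=12$ and $n=13$.

Part (a) comes from a statement with no topological hypothesis.

\begin{main}\label{thm2}
Let $M^n$ be a complete, connected Riemannian manifold with $0<\sect\le1$. Suppose that $M$ contains a minimal $2$-sphere of area $4\pi$, or that $M$ is closed, simply connected, of even dimension and has a closed geodesic of length $2\pi$. Let $F\colon\sph^k\to M$ be a unit sphere of the largest possible dimension. Then $k\ge2$, and either $M$ has constant curvature $1$, or $k<n$ and
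\[
k\le\rho(n-k).
\]
In the second case the inequality is strict if $F^*TM$ is stably trivial.
\end{main}

The projective lines in the complex, quaternionic and Cayley planes give equality, with $k=n-k=2,4,8$.

\begin{corm}\label{cor3}
Let $M^n$ be complete and connected with $0<\sect\le1$.
\begin{enumerate}
\item[(a)] If $n=2^j+1$ with $j\ge1$ and $M$ contains a minimal $2$-sphere of area $4\pi$, then $M$ has constant curvature $1$.
\item[(b)] If $n=4$ and $M$ is closed, simply connected and has a closed geodesic of length $2\pi$, then $M$ is isometric to $\sph^4$ or has $\cp^2$ as a connected summand.
\end{enumerate}
\end{corm}

Let us describe the earlier work. L.\ Mazet and H.\ Rosenberg \cite{MR} extended Calabi's theorem to dimension three: a complete $3$-manifold with $0\le\sect\le1$ and an embedded minimal sphere of area $4\pi$ is $\sph^3$ or a quotient of $\sph^2\times\R$. The results known to us in higher dimensions assume either pinching or a lower bound on a Morse index. Closed geodesics of extremal length in quarter pinched manifolds were studied by Y.\ Tsukamoto \cite{Tsukamoto} and M.\ Sugimoto \cite{Sugimoto}. V.\ Toponogov \cite{Toponogov} showed that if $\sect\le1$ and $\inj M\ge\pi$, then a closed geodesic of length $2\pi$ and index $k-1$ lies in a unit $k$-sphere. Mazet \cite{Mazet} proved that a manifold with $\sect\le1$ has constant curvature if it contains a minimal $2$-sphere of area $4\pi$ and index at least $n-2$. Theorem~\ref{thm1} shows that on positively curved spheres the index assumption is superfluous in infinitely many dimensions, and cannot be dropped in infinitely many others.

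Radon--Hurwitz numbers also occur in the work of D.\ Ferus on totally geodesic foliations \cite{Ferus}. The inequality $k<\rho(n-k)$ is the one that governs fibrations of $\R^n$ by pairwise skew $k$-planes, as shown by V.\ Ovsienko and S.\ Tabachnikov \cite{OT}. In those settings the relevant family of invertible matrices comes from the neighboring leaves. Here we have only one sphere, and the matrices come from its normal holonomy.

There are three sections. In Section 1 we prove that all periodic parallel fields along a great circle are tangent to a unit sphere. Hence the normal holonomy of a largest unit sphere has no fixed vector along any great circle. In Section 2 we combine this with a theorem of J.\ F.\ Adams to obtain the rigidity statements. Section 3 contains the examples needed for Theorem~\ref{thm1}(b).

\section{Parallel Fields are Tangent to Unit Spheres}

In this section $M$ is complete with $0<\sect\le1$, and geodesics have unit speed unless another parameterization is given. For a closed geodesic $\gamma\colon\R/2\pi\Z\to M$, let $\cP$ be the Euclidean space of $2\pi$-periodic parallel fields along $\gamma$ that are normal to $\gamma$. We write $S(\cP)$ for its unit sphere.

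\begin{prop}\label{prop:ext}
Suppose that $\inj M\ge\pi$, or that $\gamma$ is a great circle of a unit $2$-sphere in $M$. If $m=\dim\cP\ge1$, then $\gamma$ is a great circle of a unit $(m+1)$-sphere in $M$.
\end{prop}

When $\inj M\ge\pi$ this is a form of Toponogov's theorem. That bound is not available in odd dimensions, so we give a proof that covers both cases.

The plan is as follows. Moving $\gamma$ in the direction of $E\in S(\cP)$ shortens it, and the shorter curve lies within distance $\pi/2$ of a center. As the displacement tends to zero, the centers accumulate at poles of totally geodesic hemispheres bounded by $\gamma$. Such a hemisphere need not a priori leave $\gamma$ in the direction $E$, but a degree argument shows that every direction in $S(\cP)$ occurs.

\subsection{Preliminaries}\hfill

For $x\in M$ let $B_x\subset T_xM$ be the open ball of radius $\pi$. The map $\exp_x$ is a local diffeomorphism on $B_x$, and we give $B_x$ the pulled back metric $g$. Put $r(v)=\|v\|$ and $h=\cos r$. The Hessian comparison theorem gives
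\begin{equation}\label{eq:hess}
\Hess h+h\,g\le0\qquad\text{on }B_x.
\end{equation}
If $\beta\colon[0,\ell]\to B_x$ is a geodesic with $\ell<\pi$, then $y=h\circ\beta$ satisfies $y''+y\le0$. Consequently
\begin{equation}\label{eq:sturm}
y(s)\le y(0)\cos s+y'(0)\sin s .
\end{equation}
Applying this from the midpoint of $\beta$ in both directions and adding, we get
\begin{equation}\label{eq:mid}
y(0)+y(\ell)\le2\cos(\ell/2)\,y(\ell/2).
\end{equation}

We need two equality statements. The first is standard.

\begin{lem}\label{lem:jacobi}
Let $J$ be a normal Jacobi field along a geodesic with $J(0)=0$. If $J'(\pi/2)=0$, put $\ell=\pi/2$; if $J(\pi)=0$, put $\ell=\pi$. In either case $J(s)=\sin(s)Y(s)$ on $[0,\ell]$ for a parallel field $Y$.
\end{lem}

\begin{proof}
Integration by parts, the curvature bound and Wirtinger's inequality give
\[
0=\ml J',J\mr(\ell)\ge\int_0^\ell\bigl(\|J'\|^2-\|J\|^2\bigr)\,ds\ge0.
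\]
The assertion is the equality case of Wirtinger's inequality.
\end{proof}

The second turns such Jacobi fields into totally geodesic surfaces; compare the spherical slices of \cite[Proposition 1.3]{SSW}.

\begin{lem}\label{lem:sector}
Let $e(t)$ be a smooth curve of unit vectors in $T_xM$, and let $u(s,t)=\exp_x(s\,e(t))$ for $0\le s\le\ell\le\pi$. Suppose that $u_t=\sin(s)Y$, where $Y$ is a unit field that is parallel in $s$. Then
\[
Z=\nabla_tY+\cos(s)\,u_s
\]
is parallel in $s$ and equals $e''+e$ at $s=0$. If $Z=0$, then $e$ is a unit speed great circle and $u$ parameterizes, in polar coordinates, a totally geodesic surface of curvature $1$.
\end{lem}

\begin{proof}
The fields $u_s$ and $Y$ are orthonormal, and the Jacobi equation gives $\sect(u_s,Y)=1$. The eigenvalues of the symmetric operator $R(\cdot,Y)Y$ are at most $1$, so $R(u_s,Y)Y=u_s$. Therefore
\[
\nabla_s\nabla_tY=R(u_s,u_t)Y=\sin(s)\,u_s,
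\]
which says that $\nabla_sZ=0$. At $s=0$ we have $Y=e'$ and $u_s=e$.

The metric induced by $u$ is $ds^2+\sin^2(s)\,dt^2$. If $Z=0$, then the vectors $\nabla_su_s=0$, $\nabla_su_t=\cos(s)Y$ and $\nabla_tu_t=-\sin(s)\cos(s)u_s$ are all tangent to the surface.
\end{proof}

\subsection{Liftable loops have centers}\hfill

By the Gauss lemma, a piecewise smooth path of length less than $\pi$ starting at $x$ has a unique lift to $B_x$ starting at the origin, and along the lift $r$ is at most the arc length. A loop at $x$ of length less than $2\pi$ can be cut into two such paths issuing from $x$. We call the loop \emph{liftable} if the two lifts have the same endpoint. Equivalently, it is the image of a loop in $B_x$ based at the origin.

Liftability is preserved under deformations through loops of length less than $2\pi$ in which the lengths of subarcs vary continuously, even if the base point moves. This is the principle behind Klingenberg's long homotopy lemma (see \cite[Chapter 5]{CE}). Indeed, the endpoints of the two lifts vary continuously in $TM$, and they have the same image under the map
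\[
TM\to M\times M,\qquad v\in T_xM\mapsto(x,\exp_xv).
\]
This map is a local diffeomorphism on $\{\|v\|<\pi\}$, so the set of parameters at which the endpoints agree is open and closed. In particular, liftability does not depend on which point of the loop is the base point.

The choice of center in the next lemma is taken from R.\ Horn's proof of Fenchel's theorem \cite{Horn}.

\begin{lem}\label{lem:center}
Let $\sigma\colon\R/2\pi\Z\to M$ be a smooth liftable loop with $\|\sigma'\|<1$. Then there are a point $c\in M$ and a closed lift $\tilde\sigma$ of $\sigma$ to $B_c$ with $r\circ\tilde\sigma<\pi/2$. Both can be chosen to depend continuously on $\sigma$, where loops carry the $C^1$ topology.
\end{lem}

\begin{proof}
Let $\xi\in B_{\sigma(0)}$ be the value at $t=\pi$ of the closed lift of $\sigma$. Put $\beta(s)=\exp(s\xi)$ for $s\in[0,1]$, and $c=\beta(1/2)$. The geodesic $\beta$ has length less than $\pi$. Together with either half of $\sigma$ it forms a loop of length less than $2\pi$, which is liftable by the choice of $\xi$.

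Given $t$, take the half of $\sigma$ containing the parameter $t$ and lift the corresponding loop to $B_{\sigma(t)}$. Then $\beta$ lifts to a geodesic whose endpoints have radii $r_0,r_1$ with $r_0+r_1<\pi$. Thus $\cos r_0+\cos r_1>0$, and by \eqref{eq:mid} the midpoint $\eta(t)$ of the lifted geodesic satisfies $\|\eta(t)\|<\pi/2$. Of course $\exp\eta(t)=c$.

The vector $\eta(t)$ is continuous in $t$ on each half. At $t=0$ and $t=\pi$ the lift of $\beta$ is radial, so there the two halves give the same vector. We obtain $\tilde\sigma$ by reversing these geodesics:
\[
\tilde\sigma(t)=-\frac{d}{ds}\Big|_{s=1}\exp\bigl(s\,\eta(t)\bigr)\in T_cM.
\]
Each step of the construction is continuous in $\sigma$.
\end{proof}

\subsection{Every parallel field is tangent to a hemisphere}\hfill

\begin{lem}\label{lem:hemi}
Under the assumptions of Proposition~\ref{prop:ext}, let $E_0\in S(\cP)$. Then there is a totally geodesic isometric immersion of a closed hemisphere of $\sph^2$ into $M$ with boundary $\gamma$ and inward conormal $E_0$.
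\end{lem}

\begin{proof}
For $E\in S(\cP)$ put $\sigma_{\eps,E}(t)=\exp(\eps E(t))$. The Jacobi equation gives
\[
\|\sigma_{\eps,E}'(t)\|^2=1-\eps^2\,\sect\bigl(E(t),\gamma'(t)\bigr)+O(\eps^3),
\]
uniformly in $E$ and $t$. As the curvature is positive, there is an $\eps_0\in(0,\pi/4)$ such that $\|\sigma_{\eps,E}'\|<1$ whenever $0<\eps\le\eps_0$.

These loops are liftable. This is clear if $\inj M\ge\pi$. Otherwise let $\pm E_1\in S(\cP)$ be the unit normals of $\gamma$ in the given $2$-sphere. The loops $\sigma_{\eps,\pm E_1}$ are circles of latitude and shrink to the poles through shorter circles, so they are liftable. If $m=1$ there are no other loops to consider, and if $m\ge2$ then $S(\cP)$ is connected.

Apply Lemma~\ref{lem:center} to $\sigma=\sigma_{\eps,E}$ to obtain $c$ and $\tilde\sigma$. For each $t$, lift the geodesic of length $\eps$ from $\sigma(t)$ back to $\gamma(t)$, starting at $\tilde\sigma(t)$. The endpoints form a closed lift $\tilde\gamma$ of $\gamma$ to $B_c$ with $r\circ\tilde\gamma<\pi/2+\eps$. The periodic function $y=h\circ\tilde\gamma$ satisfies $y''+y\le0$, and hence
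\begin{equation}\label{eq:mean}
\int_0^{2\pi}y\,dt\le0 .
\end{equation}
Let $W_{\eps,E}$ be the field along $\gamma$ that corresponds under $d\exp_c$ to $\nabla h$ along $\tilde\gamma$. By \eqref{eq:sturm},
\[
0<h(\tilde\sigma(t))\le y(t)\cos\eps+\ml W_{\eps,E}(t),E(t)\mr\sin\eps .
\]
Integrating and using \eqref{eq:mean}, we find
\[
\int_0^{2\pi}\ml W_{\eps,E},E\mr\,dt>0.
\]
Let $G_\eps(E)$ be the $L^2$-orthogonal projection of $W_{\eps,E}$ to $\cP$. Then $G_\eps$ is continuous and $\ml G_\eps(E),E\mr>0$ for all $E$. So the map $G_\eps/\|G_\eps\|\colon S(\cP)\to S(\cP)$ is homotopic to the identity, and therefore onto.

Now choose $\eps_i\to0$ and $E^i\in S(\cP)$ such that $G_{\eps_i}(E^i)$ is a positive multiple of $E_0$. The corresponding lifts $\tilde\gamma_i$ lie in a compact subset of $\{\|v\|<\pi\}\subset TM$ and are uniformly Lipschitz. A subsequence converges to a closed lift $\tilde\gamma$ of $\gamma$ to some ball $B_c$, with $r\circ\tilde\gamma\le\pi/2$. The fields $W_{\eps_i,E^i}$ converge to the field $W$ defined by $\nabla h$ along $\tilde\gamma$.

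In the limit $y\ge0$, so \eqref{eq:mean} forces $y\equiv0$. Thus $r\equiv\pi/2$ on $\tilde\gamma$, and $W$ is a unit normal field. Along $\tilde\gamma$ we have $\Hess h\le0$ by \eqref{eq:hess}, while $\Hess h(\tilde\gamma',\tilde\gamma')=y''=0$. Hence $\tilde\gamma'$ lies in the kernel of $\Hess h$, which means that $W$ is parallel. So $W\in S(\cP)$, and $W$ is the limit of the projections $G_{\eps_i}(E^i)$. It follows that $W=E_0$.

Write $\tilde\gamma=\frac\pi2e$ and $u(s,t)=\exp_c(s\,e(t))$ for $0\le s\le\pi/2$. At $s=\pi/2$ we have $u_t=\gamma'$ and $u_s=-E_0$, so that $\nabla_su_t=-\nabla_tE_0=0$. By Lemma~\ref{lem:jacobi}, $u_t=\sin(s)Y$ with $Y$ parallel in $s$ and $Y(\pi/2,t)=\gamma'(t)$. Since $\gamma$ is a geodesic, the field $Z$ of Lemma~\ref{lem:sector} vanishes at $s=\pi/2$, and hence everywhere. That lemma shows that $u$ is the required hemisphere.
\end{proof}

\subsection{The hemispheres form a sphere}\hfill

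\begin{proof}[Proof of Proposition~\ref{prop:ext}]
Put $p=\gamma(0)$ and $q=\gamma(\pi)$. Let $V\subset T_pM$ be spanned by $\gamma'(0)$ and the vectors $E(0)$ with $E\in\cP$, so that $\dim V=m+1$. Define a linear isometric embedding $I\colon V\to T_qM$ by
\[
I\gamma'(0)=-\gamma'(\pi),\qquad IE(0)=E(\pi).
\]
Every unit vector $w\in V$ has the form $\cos\theta\,\gamma'(0)+\sin\theta\,E(0)$ with $\theta\in[0,\pi]$ and $E\in S(\cP)$. For $0\le s\le\pi$ the geodesic $\exp_p(sw)$ runs in the hemisphere that Lemma~\ref{lem:hemi} provides for $E$. It therefore reaches $q$ at time $\pi$ with velocity $-Iw$.

View $\sph^{m+1}$ as the unit sphere of $\R\oplus V$ and set
\[
F(\cos s,\sin(s)w)=\exp_p(sw)=\exp_q\bigl((\pi-s)Iw\bigr).
\]
The two expressions show that $F$ is smooth. If $e(t)$ is a unit speed great circle in the unit sphere of $V$, then the Jacobi fields of the variation $\exp_p(s\,e(t))$ vanish at $s=0$ and $s=\pi$. By Lemmas~\ref{lem:jacobi} and~\ref{lem:sector}, the restriction of $F$ to any great $2$-sphere through the poles is isometric and totally geodesic. Every great circle of $\sph^{m+1}$ lies in such a $2$-sphere. Hence $F$ maps unit speed geodesics to unit speed geodesics, and so it is a unit $(m+1)$-sphere.
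\end{proof}

\section{The Normal Holonomy of a Largest Unit Sphere}

Let $\xi$ be the tautological line bundle over $\rp^j$, and let $\varphi(j)$ be the number of integers $i$ with $0<i\le j$ and $i\equiv0,1,2,4\pmod 8$. From the definitions one checks that
\begin{equation}\label{eq:rho}
2^{\varphi(j)}\text{ divides }N\quad\Longleftrightarrow\quad j<\rho(N).
\end{equation}
We will use the following computation \cite[Theorem 7.4]{Adams}.

\begin{thm}[Adams]
The group $\widetilde{KO}(\rp^j)$ is cyclic of order $2^{\varphi(j)}$, and it is generated by $\xi-1$.
\end{thm}

Call a continuous map $A\colon\sph^j\to\GL_N(\R)$ \emph{odd} if $A_{-w}=-A_w$. The classical Hurwitz--Radon matrices give odd maps whenever $j<\rho(N)$.

\begin{lem}\label{lem:odd}
Let $k\ge2$ and let $A\colon\sph^{k-1}\to\GL_N(\R)$ be odd. Then $k\le\rho(N)$. If $A$ becomes null homotopic after adding an identity block, then $k<\rho(N)$.
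\end{lem}

\begin{proof}
The bundle $N\xi$ over $\rp^j$ is the quotient of $\sph^j\times\R^N$ by $(w,z)\sim(-w,-z)$. An odd map $A$ on $\sph^j$ trivializes it by $[w,z]\mapsto A_wz$, and then $2^{\varphi(j)}$ divides $N$ by Adams' theorem. With $j=k-1$ and \eqref{eq:rho} this gives the first claim.

For the second, take a large multiple $N'$ of $2^{\varphi(k)}$ and an odd map $B\colon\sph^k\to\GL_{N'}(\R)$. The restriction of $B$ to the equator $\sph^{k-1}$ is null homotopic, and hence so is $A\oplus B$. Extend $A\oplus B$ over the upper hemisphere, and then over the lower one by oddness. We conclude that $2^{\varphi(k)}$ divides $N+N'$, and therefore divides $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
A minimal $2$-sphere of area $4\pi$ is a unit $2$-sphere. Under the alternative assumption $\inj M\ge\pi$ by Klingenberg's estimate. Moreover $\cP\neq0$ by Synge's argument: the holonomy of the closed geodesic is an orientation preserving isometry of its odd dimensional normal space. Proposition~\ref{prop:ext} then applies. In both cases $k\ge2$.

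If $k=n$, then $F$ is a Riemannian covering and $M$ has constant curvature $1$. Suppose that $N=n-k>0$, and let $\nu$ be the normal bundle of $F$. Since $F$ is totally geodesic, parallel transport preserves the splitting $F^*TM=T\sph^k\oplus\nu$.

Let $\gamma$ be any great circle of $F$. It lies in a unit $2$-sphere, so Proposition~\ref{prop:ext} and the maximality of $k$ give $\dim\cP\le k-1$. The fields tangent to $\sph^k$ already account for $k-1$ dimensions of $\cP$. Hence the holonomy of $\nu$ along $\gamma$ fixes no nonzero vector.

Fix $p\in\sph^k$. For a unit vector $w\in T_p\sph^k$ let $P_w\colon\nu_p\to\nu_{-p}$ be parallel transport along the half great circle with initial velocity $w$. After choosing orthonormal bases of the two fibers, $P\colon\sph^{k-1}\to\GL_N(\R)$ is a clutching function for $\nu$. The holonomy along the full great circle is $P_{-w}^{-1}P_w$. As it fixes no nonzero vector, the matrix
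\[
A_w=P_w-P_{-w}
\]
is invertible. The map $A$ is odd, and Lemma~\ref{lem:odd} gives $k\le\rho(N)$.

Since $P_w$ and $P_{-w}$ are orthogonal, $P_w-\tau P_{-w}$ is also invertible for $0\le\tau<1$. Thus $A$ is homotopic to $P$. If $F^*TM$ is stably trivial, then so is $\nu$, because $T\sph^k$ is stably trivial. In that case $P$, and hence $A$, becomes null homotopic after adding an identity block, and Lemma~\ref{lem:odd} gives $k<\rho(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}(a)]
Let $M$ be a homotopy $n$-sphere with a metric as in the Question, and let $F$ be as in Theorem~\ref{thm2}. If $k<n$, then $F$ is null homotopic and $F^*TM$ is trivial. This gives $2\le k<\rho(n-k)$, contrary to the hypothesis on $n$. So $k=n$, and the covering $F$ is an isometry.

For the last assertion let $2\le k<n$, and let $2^a$ be the largest power of $2$ dividing $n-k$. Then
\begin{equation}\label{eq:dyadic}
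\rho(n-k)\le2^a<n\qquad\text{and}\qquad k\equiv n\pmod{2^a}.
\end{equation}
If $n=2^j$, then $2^a$ divides $k$, so $k\ge\rho(n-k)$. If $n=2^j+1$, then $2^a$ divides $k-1$, so $k>\rho(n-k)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor3}]
Part (a) follows from Theorem~\ref{thm2} and the last inequality above.

In (b), suppose that $M$ is not isometric to $\sph^4$. Then $k\le\rho(4-k)$ forces $k=2$. Equality holds, so $\nu$ is not stably trivial and its Euler number $e$ is odd. The curvature of $\nu$ is $\ml R(e_1,e_2)e_3,e_4\mr$ up to sign, where $e_1,\dots,e_4$ is an adapted orthonormal frame. By Berger's inequality (see \cite{Karcher}) its absolute value is at most $\frac23(\max\sect-\min\sect)\le\frac23$. Thus $2\pi|e|\le\frac23\cdot4\pi$, and so $e=\pm1$.

The sphere $F$ is embedded, since a double point would give a geodesic loop of length at most $\pi$, whereas $\inj M\ge\pi$. A tubular neighborhood of it is therefore diffeomorphic to $\cp^2$ with a ball removed.
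\end{proof}

\section{Examples}

We now prove Theorem~\ref{thm1}(b). The metrics come from round spheres by J.\ Cheeger's deformation \cite{Cheeger} along an action of the unit quaternions. Positivity of the curvature is automatic, and the work lies in locating its maximum. In odd dimensions the metrics are familiar homogeneous ones.

\subsection{Dimensions $n=4d+2$}\hfill

Let $d\ge1$, identify $\im\HH$ with $\R^3$, and consider the product of round spheres
\[
Q=\bigl\{(z,x,y)\in\HH\oplus\im\HH\oplus\HH^d:\ |z|=2,\ |x|^2+|y|^2=100\bigr\}.
\]
The unit quaternions act freely and isometrically on $Q$ by
\[
g\cdot(z,x,y)=(gz,\,gxg^{-1},\,gy).
\]
Each orbit has exactly one point with $z=2$, so the quotient $M$ is diffeomorphic to $\sph^{4d+2}$. We give $M$ the submersion metric. The set $\Sigma=\{y=0\}\subset M$ is a $2$-sphere. It is totally geodesic, being the fixed point set of the isometry $y\mapsto-y$.

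\begin{prop}\label{prop:even}
The curvature of $M$ satisfies $0<\sect\le\frac{101}{100}$. It is not constant, and it equals $\frac{101}{100}$ on the tangent planes of $\Sigma$.
\end{prop}

\begin{proof}
We work at a point $(2,x,y)$ and put
\[
\lambda=1+\tfrac14|y|^2\in[1,26],\qquad \mu=\lambda+|x|^2=104-3\lambda .
\]
Write $b=b_\parallel+b_\perp$ for the components of $b\in\im\HH$ along and orthogonal to $x$; if $x=0$, use any axis. The Killing field generated by $b$ is $b^*=(bz,\,2b\times x,\,by)$, and
\[
\|b^*\|^2=4\lambda|b_\parallel|^2+4\mu|b_\perp|^2.
\]

Let $X=(X_0,X_1,X_2)$ and $Y=(Y_0,Y_1,Y_2)$ be orthonormal horizontal vectors. Note that $X_0,Y_0\in\im\HH$. Define $A,B,C\in\im\HH$ by
\[
A=X_0\times Y_0,\qquad B=X_1\times Y_1,\qquad \ml b,C\mr=\ml bX_2,Y_2\mr .
\]
A unit vector $b$ acts on $\HH^d$ as a skew isometry, so $|C|\le|X_2\wedge Y_2|$. Since $b^*$ is linear, $\ml\nabla_Xb^*,Y\mr=\ml b,\Omega\mr$ with $\Omega=A+2B+C$. By O'Neill's formula, the plane in $M$ determined by $X$ and $Y$ has curvature
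\begin{equation}\label{eq:oneill}
K=\frac{|A|^2}{4}+\frac{|(X_1,X_2)\wedge(Y_1,Y_2)|^2}{100}
+\frac{3|\Omega_\parallel|^2}{4\lambda}+\frac{3|\Omega_\perp|^2}{4\mu}.
\end{equation}
The condition that $X$ be horizontal is
\begin{equation}\label{eq:hor}
X_0+x\times X_1+LX_2=0,\qquad\text{where}\quad \ml b,LX_2\mr=\tfrac12\ml by,X_2\mr .
\end{equation}
In particular $X$ is determined by $(X_1,X_2)$, so the second term of \eqref{eq:oneill} is positive. Hence $K>0$.

For the upper bound we use that $\sqrt{\det}$ is superadditive on positive semidefinite $2\times2$ matrices. Applied to Gram matrices, this says that the areas of the projections of the unit square spanned by $X$ and $Y$ to mutually orthogonal subspaces add up to at most $1$. Put $\alpha=|A|$ and $\beta=|B_\parallel|$. Then $|A|+|B|+|C|\le1$ and
\[
|(X_1,X_2)\wedge(Y_1,Y_2)|\le1-\alpha,\qquad
|(X_0,X_2)\wedge(Y_0,Y_2)|\le1-\beta .
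\]
We have $\|L\|\le|y|/2$, so the map $(X_0,X_2)\mapsto X_0+LX_2$ has norm at most $\sqrt\lambda$. By \eqref{eq:hor},
\[
|x|^2\beta=|(x\times X_1)\wedge(x\times Y_1)|\le\lambda(1-\beta),
\qquad\text{that is,}\qquad \beta\le\lambda/\mu .
\]
Next put $v=|A_\parallel|+|B_\parallel|+|C_\parallel|$ and $w=|A_\perp|+|B_\perp|+|C_\perp|$. The triangle inequality gives $v^2+w^2\le1$, $|\Omega_\parallel|\le v+\beta$ and $|\Omega_\perp|\le2w$. Therefore
\begin{equation}\label{eq:bound}
K\le\frac{\alpha^2}4+\frac{(1-\alpha)^2}{100}+\frac{3(v+\beta)^2}{4\lambda}+\frac{3w^2}{\mu},
\qquad 0\le\alpha\le1-\beta .
\end{equation}

Suppose first that $\lambda\ge2$. The first two terms of \eqref{eq:bound} add up to at most $\frac14$. Since $\lambda\le\mu$ and $\mu\ge26$,
\[
K\le\frac14+\frac34\Bigl(\frac1\lambda+\frac2\mu+\frac{\lambda}{\mu^2}\Bigr)+\frac3\mu
\le\frac58+\frac{21}{4\mu}<1 .
\]

Now let $1\le\lambda\le2$. Then $\mu\ge98>4\lambda$ and $\beta\le\frac1{49}$. The last two terms of \eqref{eq:bound} add up to at most $3(1+\beta)^2/(4\lambda)$. The sum of the first two is convex in $\alpha$, and on $[0,1-\beta]$ it is largest at $\alpha=1-\beta$. So
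\[
K\le f(\beta,\lambda):=\frac{(1-\beta)^2}4+\frac{\beta^2}{100}+\frac{3(1+\beta)^2}{4\lambda}.
\]
On $[0,\frac1{49}]\times[1,2]$ we have $0<\partial_\beta f<2$ and $\partial_\lambda f\le-\frac3{16}$. The derivative of $\lambda/\mu$ with respect to $\lambda$ is $104/\mu^2<\frac1{50}$. Hence $f(\lambda/\mu,\lambda)$ is decreasing in $\lambda$, and
\[
K\le f(\lambda/\mu,\lambda)\le f\bigl(\tfrac1{101},1\bigr)=\tfrac{101}{100}.
\]

Finally, for a tangent plane of $\Sigma$ we have $y=0$, $X_2=Y_2=0$ and $X_1,Y_1\perp x$. By \eqref{eq:hor}, $A=100B$, the vector $B$ is parallel to $x$, and $|B|=\frac1{101}$. Substituting in \eqref{eq:oneill} gives $K=\frac{101}{100}$. Since $K<1$ where $\lambda\ge2$, the curvature is not constant.
\end{proof}

After rescaling, $M$ satisfies $0<\sect\le1$ and $\Sigma$ is a unit $2$-sphere. It is minimal of area $4\pi$, and its great circles are closed geodesics of length $2\pi$.

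\subsection{Dimensions $n=4d+3$}\hfill

Let $d\ge1$ and repeat the construction without the variable $x$, now with $y\in\HH^{d+1}$ and $|y|=10$. The quotient is $\sph^{4d+3}$ with the fibers of the quaternionic Hopf fibration shrunk. In the notation above, $\|b^*\|^2=104|b|^2$ and $X_0=-LX_2$ with $\|L\|\le5$. Thus $\alpha\le25|X_2\wedge Y_2|\le25(1-\alpha)$, that is, $\alpha\le\frac{25}{26}$. By convexity in $\alpha$,
\[
0<K=\frac{\alpha^2}4+\frac{|X_2\wedge Y_2|^2}{100}+\frac{3|A+C|^2}{104}
\le\frac{\alpha^2}4+\frac{(1-\alpha)^2}{100}+\frac3{104}\le\frac{13}{50}.
\]
The $3$-sphere $\{y\in\HH\oplus0\}$ is the fixed point set of an isometry, so it is totally geodesic. On its tangent planes $A=25C$ and $|C|=|X_2\wedge Y_2|=\frac1{26}$, which gives $K=\frac{13}{50}$. Planes with $X_2,Y_2\perp\HH y$ have $\alpha=0$ and smaller curvature. After rescaling we obtain a metric of nonconstant curvature with $0<\sect\le1$ that contains a unit $3$-sphere, and hence a unit $2$-sphere. This completes the proof of Theorem~\ref{thm1}.

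\subsection{The remaining dimensions}\hfill

Table~\ref{Ta:first} records the answer to the Question in low dimensions.

\begin{table}[!ht]
\begin{center}
\begin{tabular}{|c|c|c|}\hline
\textbf{Dimension} & \textbf{Answer} & \textbf{Reference}\\ \hline\hline
$2,\ 3$ & yes & \cite{AH}, \cite{MR}; also Theorem~\ref{thm1}(a)\\ \hline
$4,\ 5,\ 8,\ 9,\ 16,\ 17$ & yes & Theorem~\ref{thm1}(a)\\ \hline
$6,\ 7,\ 10,\ 11,\ 14,\ 15,\ 18,\ 19$ & no & Theorem~\ref{thm1}(b)\\ \hline
$12,\ 13$ & open & \\ \hline
\end{tabular}
\end{center}
\caption{Calabi rigidity on the $n$-sphere for $n\le19$.}
\label{Ta:first}
\end{table}

By Theorem~\ref{thm2}, a counterexample on $\sph^{12}$ would have to contain a unit $4$-sphere, and one on $\sph^{13}$ a unit $5$-sphere. We do not know whether such metrics exist, or more generally whether the arithmetic condition in Theorem~\ref{thm1}(a) is necessary as well as sufficient.

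\end{document}
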